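\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\A}{\mathbb A}
\newcommand{\mic}{\chi^{mic}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\ev}{ev}

\title{Characteristic cycles of induced representations, theta functions and micro-packets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Arancibia Robert showed that the characteristic cycle of an induced representation is the sum of an explicit term and a boundary term, which he left undetermined. We determine the boundary term. For every real reductive group, its coefficients are the Hilbert--Samuel multiplicities of explicit varieties. For the general linear groups over $\mathbb R$, $\C$ and $\mathbb H$ we evaluate them as weighted counts of broken lines in an explicit scattering diagram. This gives a combinatorial formula for the characteristic cycles of all orthogonal and symplectic orbit closures in the flag variety of $GL_n$. It also describes every micro-packet of every real unitary group, at any infinitesimal character. Finally, for simply laced groups with discrete series, we characterize the Adams--Johnson packets by multiplicity one.
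\end{abstract}

\tableofcontents

\section{Introduction}

Adams, Barbasch and Vogan \cite{ABV} attach a micro-packet to each Langlands parameter of a real reductive group. Its members are read off from characteristic cycles of perverse sheaves on a flag variety of the dual group. Much is now known for parameters of Arthur type \cite{AM,AIMV,Ya}. For a general parameter one needs the cycles themselves, and formulas for these have been confined to special families (see for example \cite{BF,Ti,Zi}).

Let $G$ be a connected complex reductive group with Cartan involution $\theta$ and flag variety $X_G$, and put $K=G^\theta$. Let $Q$ be a real or $\theta$-stable parabolic subgroup with $\theta$-stable Levi factor $L$, and let $I_L^G$ be the geometric induction functor. The main geometric theorem of \cite{Ar} states that
\begin{equation}\label{eq:old}
CC(I_L^G\mathcal F)=\sum_{S_L}\mic_{S_L}(\mathcal F)\,[\overline{T^*_{K\cdot S_L}X_G}]+CC_\partial ,
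\end{equation}
where $CC_\partial$ lies over the boundary of $K\cdot X_L$ (see also \cite{BST}). It is used there to prove that Adams--Johnson packets are micro-packets. If $Q$ is $\theta$-stable, the boundary is empty. The purpose of this article is to find $CC_\partial$ when $Q$ is real.

For arbitrary $G$ we attach to each orbit $S_L$ a subvariety $W(S_L)$ of $T^*(G/K)$. Theorem \ref{theo:general} gives
\begin{equation}\label{eq:new}
CC(I_L^G\mathcal F)=\sum_{S,S_L}a(S,S_L)\,\mic_{S_L}(\mathcal F)\,[\overline{T^*_SX_G}],
\end{equation}
where $a(S,S_L)$ is the multiplicity of $W(S_L)$ along the conormal bundle of $S$. This is a short step beyond the open embedding theorem of Ginzburg.

Our main result, Theorem \ref{theo:main}, evaluates these integers for the general linear groups over $\mathbb R$, $\C$ and $\mathbb H$. An orbit $S$ is then encoded by a permutation, which we view as a point $[S]$ of a lattice. That lattice indexes theta functions in the sense of \cite{GHKK}. For $S_L=S_1\times\dots\times S_r$ we prove that
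\[
a(S,S_L)=\text{the coefficient of }\vartheta_{[S]}\text{ in }\vartheta_{[S_1]}\cdots\vartheta_{[S_r]} .
\]
The right side is a finite positive count of broken lines. The same rule gives the characteristic cycle of every standard sheaf.

There are two applications. Theorem \ref{theo:unitary} describes the micro-packet of any Langlands parameter of a unitary group, with multiplicities. The parameter need not be regular, of Arthur type, or factor through a Levi subgroup. Theorem \ref{theo:AJ} is a converse to the comparison in \cite{Ar}. For simply laced groups, in the component of the discrete series at trivial infinitesimal character, the Adams--Johnson packets are the only multiplicity free micro-packets.

One would like a combinatorial rule for every real group. We do not obtain one: outside the three families above, our answer is the geometric formula (\ref{eq:new}).

Section 2 treats arbitrary groups. Section 3 relates theta functions to the fusion of Mirkovi\'c--Vilonen cycles. Section 4 shows that the conormal varieties of the three families are made of such cycles, for $Sp_{2n}$, $SL_{2n}$ and $Spin_{2n}$, and that parabolic induction becomes fusion. Section 5 concerns micro-packets.

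Let us mention the closest earlier work. The fusion product is studied in \cite{BKK,BDK}, and the tropical description of the cycles comes from \cite{Ka1,GS}. For Schubert varieties of type $A$, which is our complex case, characteristic cycles are related to the Mirkovi\'c--Vilonen basis in \cite{FGMRZ}. The comparison with theta functions in Section 3 was suggested by Kamnitzer \cite{Ka2}. We prove it here because we need it. The proof rests on the curve counting theorem of Mandel \cite{Ma} (see also Keel--Yu \cite{KY}), and our use of the volume form is inspired by the skeletal curves of \cite{KY}.

\section{Geometric induction}

Fix a Borel subgroup $B$ and put $Y=G/K$, with base point $o$. Taking inverse images in $G$ matches $K$-orbits on $X_G$ with $B$-orbits on $Y$, and preserves microlocal multiplicities. We work on $Y$ and write $T^*_S$ for $T^*_SY$. Characteristic cycles depend only on Euler characteristics of stalks, and are normalized to be effective on perverse sheaves.

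For $y\in Y$, let $\theta_y$ be the corresponding conjugate of $\theta$ and $\mathfrak p_y$ its $(-1)$-eigenspace. An invariant form identifies $T^*_yY$ with $\mathfrak p_y$. Consider the scheme
\[
\mathcal Z=\{(y,\gamma)\in T^*Y:\gamma\in\mathfrak b\},\qquad \pi:\mathcal Z\to\mathfrak t=\mathfrak b/[\mathfrak b,\mathfrak b].
\]
The fibre $\pi^{-1}(0)$ is the zero fibre of the moment map of $B$, and its components are the $\overline{T^*_S}$. Let $\len(S)\geq1$ be its length at the generic point of $T^*_S$.

\begin{prop}[Theorem 3.2 \cite{Gi}; see also \cite{SV}]\label{prop:ginzburg}
Let $f\in\C[Y]$, let $j$ be the inclusion of $\{f\neq0\}$, and let $\mathcal G$ be constructible on that set. Then
\[
CC(Rj_*\mathcal G)=CC(j_!\mathcal G)=\lim_{s\to0}\,\big(CC(\mathcal G)+s\,d\log f\big).
\]
The limit is the cycle cut out by $s=0$ on the closure of the family in $T^*Y\times\C$.
\end{prop}

If $f$ restricts on an orbit $S'$ to a nonzero $B$-eigenfunction of weight $\sigma\in\mathfrak t^*\cong\mathfrak t$, then
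\begin{equation}\label{eq:shift}
T^*_{S'}+s\,d\log f\subset\pi^{-1}(s\sigma).
\end{equation}
We use this in two situations.

\textbf{Standard sheaves.} Let $j_{S'}$ be the inclusion of an orbit, and define $b(S,S')$ by
\[
CC\big(j_{S'!}\C[\dim S']\big)=\sum_Sb(S,S')\,[\overline{T^*_S}].
\]
Since $Y$ is affine and $B$ is solvable, the ideal of the boundary in $\C[\overline{S'}]$ contains a nonzero eigenfunction. Extend it to $f\in\C[Y]$. Then $S'$ is closed in $\{f\ne0\}$, so the cycle above is the limit of (\ref{eq:shift}). The special fibre of that family is a closed subscheme of $\pi^{-1}(0)$. Hence
\begin{equation}\label{eq:bound}
b(S,S')\leq\len(S).
\end{equation}

\textbf{Induced sheaves.} Let $Q=LU_Q\supset B$ be real, that is, opposite to $\theta Q$. Choose a finite dimensional irreducible representation with a covector $v^*$ whose line has stabilizer $Q$. Let $v$ be the $\theta Q$-eigenvector with $v^*(v)=1$, and put
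\begin{equation}\label{eq:f}
f(gK)=v^*\big(g\,\theta(g)^{-1}v\big).
\end{equation}
This is a $Q$-eigenfunction, whose weight is an element $\sigma\in\mathfrak p_o$ with centralizer $L$. It is nonzero exactly where $g^{-1}Qg$ is opposite to its $\theta$-conjugate, that is, on the open orbit $Q\cdot o\cong U_Q\times L/K_L$.

In this model $I_L^G\mathcal F$ is the direct image to $Y$ of the pullback of $\mathcal F$ to $Q\cdot o$. We include the shift that preserves perversity. For a $(B\cap L)$-orbit $S_L$ in $L/K_L$, define
\[
W(S_L)=\overline{U_Q\cdot\{(y,\xi+s\sigma):(y,\xi)\in T^*_{S_L}(L/K_L),\ s\in\C\}}\subset\mathcal Z .
\]

\begin{theo}\label{theo:general}
Let $a(S,S_L)$ be the Hilbert--Samuel multiplicity of $W(S_L)$ at the generic point of $T^*_S$, and zero if $T^*_S\not\subset W(S_L)$. Then (\ref{eq:new}) holds for every $K_L$-equivariant constructible complex $\mathcal F$.
\end{theo}

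\begin{proof}
We may assume $Q\ne G$. Then $W=W(S_L)$ is the closure of the family (\ref{eq:shift}) for $S'=U_Q\cdot S_L$. By Proposition \ref{prop:ginzburg}, Equation (\ref{eq:new}) holds with $a(S,S_L)$ replaced by the length of $\mathcal O/s\mathcal O$, where $\mathcal O$ is the one dimensional local ring of $W$ along $T^*_S$. It suffices to show that the maximal ideal of $\mathcal O$ is integral over $s\mathcal O$.

Take local coordinates $(z,x)$ on $Y$ with $S=\{x=0\}$, and dual coordinates $(\zeta,\eta)$. The maximal ideal is generated by $x,\zeta,s$. After extending the residue field, a completed branch of the normalization of $\mathcal O$ is a ring $F[[\tau]]$, where $s=\tau^e$ and $F$ is finite over $\C(z,\eta)$.

On $W$ the Liouville form $\zeta\,dz+\eta\,dx$ equals $s\,d\log f$. So $h=x\cdot\eta$ satisfies
\[
dh=s\,d\log f+x\,d\eta-\zeta\,dz .
\]
Evaluating on $\tau\partial_\tau$, and using $h|_{\tau=0}=0$, gives $h\in sF[[\tau]]$. Evaluating on the $\partial_{\eta_i}$ and $\partial_{z_j}$ then gives $x_i,\zeta_j\in sF[[\tau]]$, as required.
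\end{proof}

For split groups, the bound on the support in (\ref{eq:old}) cannot be improved.

\begin{cor}\label{cor:split}
Suppose the real form is split, and let $S_0$ be the open orbit. Then
\[
b(S,S_0)=\len(S),\qquad \sum_{S_L}a(S,S_L)\len(S_L)=\len(S).
\]
In particular, every boundary orbit occurs in $CC_\partial$ for some $\mathcal F$.
\end{cor}

\begin{proof}
Take $Q=B$ in (\ref{eq:f}). If $\pi(y,\gamma)=s\sigma$ with $s\neq0$, then $\theta_y\mathfrak b$ is opposite to $\mathfrak b$, so $y\in S_0$. Since $\dim B=\dim Y$, the scheme $\pi^{-1}(s\sigma)$ is the reduced graph of $s\,d\log f$. The scheme $\pi^{-1}(\C\sigma)$ has dimension $\dim Y+1$ and is defined by $\dim Y-1$ equations. It is therefore Cohen--Macaulay and flat over $\C\sigma$. This gives the first equality. The second follows by induction in stages.
\end{proof}

\section{Theta functions and fusion}

\subsection{Theta functions}

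Let $\Lambda$ be a lattice. Suppose given linearly independent primitive vectors $d_k\in\Lambda$ and primitive covectors $\phi_k$, such that the matrix $(\phi_j(d_k))$ is skew-symmetrizable. We recall Theorems 1.12, 1.13 and Proposition 6.4 \cite{GHKK}.

A \textbf{wall} is a rational cone $\mathfrak d$ spanning a hyperplane $\phi^\perp$, with $\phi$ primitive, together with a series $f\in1+z^p\Z[[z^p]]$. Here $p\in\phi^\perp$ is a nonzero element of $\Lambda^+=\sum\N d_k$. Crossing the wall acts by $z^{p'}\mapsto z^{p'}f^{\pm\phi(p')}$.

The \textbf{initial walls} are $(\phi_k^\perp,1+z^{d_k})$. Up to equivalence there is a unique way, constructed order by order, to add walls with $p\notin\mathfrak d$ so that crossing along any loop is the identity.

A \textbf{broken line} for $P\in\Lambda$ is a piecewise linear path coming from infinity. Each segment has a label $cz^p$ and velocity $-p$. The first label is $z^P$, and on crossing a wall a label may be replaced by any term of $cz^pf^{|\phi(p)|}$.

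Fix a generic point very close to $R\in\Lambda$. Consider the pairs of broken lines for $P_1,P_2$ ending there whose final exponents add up to $R$. Let $\alpha(P_1,P_2;R)\in\N$ be the sum, over these pairs, of the product of the final coefficients. These numbers are the structure constants of a commutative associative (completed) algebra with basis $\vartheta_P$, and we write
\[
\vartheta_{P_1}\cdots\vartheta_{P_r}=\sum_R\alpha(P_1,\dots,P_r;R)\,\vartheta_R .
\]
The coefficient vanishes unless $R-\sum P_a\in\Lambda^+$, and equals $1$ for $R=\sum P_a$. Only walls of order at most that of $R-\sum P_a$ matter, so its computation is finite.

\subsection{The unipotent group}

Let $H$ be simply connected and semisimple, with opposite maximal unipotent subgroups $N,N^-$ and Cartan integers $a_{ij}=\langle\alpha_i^\vee,\alpha_j\rangle$. Fix a reduced word $(i_1,\dots,i_\ell)$ for $w_0$. Put $w_k=s_{i_1}\cdots s_{i_k}$ and $\beta_k=w_{k-1}\alpha_{i_k}$.

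Take $\Lambda=\Z^\ell$. When the letter $i_k$ occurs before position $k$, let $k^-$ be its last such position and set
\begin{equation}\label{eq:seed}
\phi_k=e^*_{k^-}-e^*_k,\qquad d_k=-e_{k^-}-e_k-\sum_{k^-<j<k}a_{i_ki_j}e_j .
\end{equation}
For $P\in\Lambda$ put $\nu(P)=\sum P_k\beta_k^\vee$. One has $\nu(d_k)=0$.

In the fundamental representation $V(\omega_i)$, let $v_i^-$ be a lowest weight vector and $v_{k,i}$ the extremal covector dual to the weight $w_k\omega_i$. For $x\in N$ put $\Delta_{k,i}(x)=v_{k,i}(xv_i^-)$, with the usual normalization, so that $\Delta_{\ell,i}=1$. Define
\[
U=\{x\in N:\Delta_{0,i}(x)\ne0\text{ for all }i\},\qquad
t_k=\Delta_{k-1,i_k}^{-1}\Delta_{k,i_k}^{-1}\prod_{j\neq i_k}\Delta_{k,j}^{-a_{ji_k}} .
\]
We use the following facts from \cite{BZ,Ze,BFZ}. For the formulation of (b), see Section 3 \cite{GHK}.

\begin{enumerate}[(a)]
\item The $t_k$ are coordinates on an open torus $\mathbb T\subset U$. The form $\Omega=\bigwedge d\log t_k$ is regular and nowhere zero on $U$. Conjugation by $\rho^\vee(c)$ divides each $t_k$ by $c$.
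\item Take a smooth toric compactification of $\mathbb T$ with a sufficiently fine fan containing the rays $d_k$. On the divisor of $d_k$, blow up the locus $1\pm t_{k^-}/t_k=0$, for a suitable sign. Let $U'$ be the complement of the strict transform of the toric boundary. Then $U$ and $U'$ agree outside codimension two.
\item On $\mathbb T$ we have $v_{k,i}\,x=\Delta_{k,i}(x)\,v_{\ell,i}\,y_k$, where
\[
y_k=y_{i^*_{k+1}}(\pm t_{k+1})\cdots y_{i^*_\ell}(\pm t_\ell)\in N^- .
\]
Here $\alpha_{i^*}=-w_0\alpha_i$, and $y_i(\cdot)$ is the root subgroup of $-\alpha_i$.
\end{enumerate}

Let $F\supset\C$ be a field. The \textbf{Lusztig datum} $L(x)\in\N^\ell$ of $x\in N(F((u)))$ is defined by
\[
\ord(v_{k,i}\,x)=-\sum_{j>k}L(x)_j\,\langle\beta_j^\vee,w_k\omega_i\rangle .
\]
It depends only on the coset $xN(F[[u]])$. It records the orbits of the loop groups of the $w_kN^-w_k^{-1}$ through that point of the affine Grassmannian \cite{Ka1}.

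\begin{lem}\label{lem:datum}
Let $x\in\mathbb T(F((u)))$.
\begin{enumerate}[i.]
\item If $\ord t(x)\in\N^\ell$, then $L(x)=\ord t(x)$.
\item Suppose that $\ord(v_{0,i}x)=\ord\Delta_{0,i}(x)$ for all $i$, and that the leading coefficients of the $t_k(x)$ are algebraically independent over $\C$. Then $\ord t(x)\in\N^\ell$.
\end{enumerate}
\end{lem}

\begin{proof}
In (i) all the $y_k$ are integral, so $\ord(v_{k,i}x)=\ord\Delta_{k,i}(x)$ by (c). The claim follows from the definition of $t_k$.

In (ii) all the $v_{\ell,i}y_0$ are integral, so $y_0\in N^-(F[[u]])$. Applying the simple root characters of $N^-$, each sum $\sum_{i_k=i}\pm t_k$ is integral. Leading terms cannot cancel in these sums, so each $t_k$ is integral.
\end{proof}

\subsection{Rational curves}

From now on $F$ is the algebraic closure of $\C(U)$, and $q\in U(F)$ is the generic point. Let $\partial_1,\dots,\partial_\ell$ be the derivations $t_i\,\partial/\partial t_i$ of $F$. They act on functions of $u$ coefficientwise.

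We repeatedly use the following remark. If $g$ is a nonzero Laurent series in $u$, and $\delta$ is a derivation of the coefficient field or $u\partial_u$, then $\delta g/g$ has no pole. Hence, for a Laurent series point $x$ of $\mathbb T$ and any such derivations,
\begin{equation}\label{eq:log}
\Omega(\delta_1x,\dots,\delta_\ell x)\ \text{ has no pole.}
\end{equation}

\begin{lem}\label{lem:curve}
Let $s_1,\dots,s_r\in\C$ be distinct. Let $h$ be a morphism from $\mathbb P^1_F\setminus\{s_a\}$ to $U$ or to $U'$ with $h(\infty)=q$.
\begin{enumerate}[i.]
\item We have $\Omega(\partial_1h,\dots,\partial_\ell h)=1$.
\item At each $s_a$, the leading coefficients of the $t_k(h)$ are algebraically independent over $\C$. Moreover $h$ avoids every subvariety of codimension two defined over $\C$.
\item If $r=1$, then $h$ is constant.
\end{enumerate}
\end{lem}

\begin{proof}
By (a) and (\ref{eq:log}), the function in (i) is regular on $\mathbb P^1$. It equals $1$ at $\infty$, which proves (i).

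Its value at $s_a$ is the logarithmic Jacobian of the leading coefficients, so these are independent. At any other point $u_0\in F$, the vectors $\partial_i(h(u_0))$ differ from the basis $(\partial_ih)(u_0)$ by multiples of $h'(u_0)$. So $h(u_0)$ has transcendence degree at least $\ell-1$. This proves (ii).

For (iii) take $s_1=0$, and replace one $\partial_i$ in (i) by $u\partial_u$. The result is regular on $\mathbb P^1$ and vanishes at $\infty$, so it is zero. Hence $u\partial_uh=0$.
\end{proof}

For $P_1,\dots,P_r\in\Lambda$ and general $s_a$, let $\eta(P_1,\dots,P_r)$ be the number of such maps $h$ to $U$ with $\ord_{s_a}t(h)=P_a$ for all $a$.

\begin{theo}[Mandel, Theorem 1.1 \cite{Ma}]\label{theo:mandel}
We have $\eta(P_1,\dots,P_r)=\alpha(P_1,\dots,P_r;0)$.
\end{theo}

Let us check that this is the statement of \cite{Ma}, with curve classes forgotten. It concerns blow-ups as in (b), with skew-symmetrizable matrix and general centres, whose interior contains no complete curve. It counts maps from a general marked $\mathbb P^1$ through a general point, with prescribed contact along the boundary divisors.

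Our centres are general up to translation by $\mathbb T$, because the $\phi_k$ are independent. The $\Delta_{k,i}$ are regular on $U'$, so a complete curve in $U'$ would lie in $\mathbb T$ or in one exceptional divisor. This is impossible, as these are affine. Finally, by Lemma \ref{lem:curve}(ii), the curves in $U$ and in $U'$ are the same, and they meet the boundary at generic points of strata. The contact condition is therefore $\ord_{s_a}t(h)=P_a$.

\subsection{Fusion}

Let $\mathcal R^\nu$ be the variety of rational maps $x:\mathbb P^1\dashrightarrow N$ with $x(\infty)=1$, such that $v_{0,i}x$ has polar divisor of degree $\nu_i=\langle\nu,\omega_i\rangle$. This is the smooth variety of based maps of degree $\nu$ to the flag variety of $H$ \cite{FM}. It is locally closed in a space of jets at $\infty$. Put $|\nu|=\sum\nu_i$.

The polar divisors define a map $\varpi:\mathcal R^\nu\to\A^{|\nu|}$. Over disjoint divisors $\mathcal R^\nu$ factorizes as a product, compatibly with the local cosets at the poles \cite{FM}. The fibre $\varpi^{-1}(0)$ has pure dimension $|\nu|$ \cite{MV}. Its components are the Mirkovi\'c--Vilonen cycles $Z_P$, for $P\in\N^\ell$ with $\nu(P)=\nu$, where $Z_P$ is the closure of $\{L(x)=P\}$ (Section 4 \cite{Ka1}).

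Let $\mathbf P=(P_1,\dots,P_r)$ with $P_a\in\N^\ell$. Placing $Z_{P_a}$ at $s_a$, for distinct $s_a$, gives a family in $\mathcal R^\nu\times\A^r$. Let $Z_{\mathbf P}$ be its closure. Its fibres have dimension at most $|\nu|$, so there is a specialized cycle $Z_{\mathbf P}(\mathbf s)$ for every $\mathbf s\in\A^r$.

\begin{prop}\label{prop:fusion}
We have $Z_{\mathbf P}(0)=\sum_R\alpha(P_1,\dots,P_r;R)\,[Z_R]$.
\end{prop}

The proof tests these cycles against a slice. Let $m>0$, $\lambda=m\rho^\vee$, $\mathbf m=(m,\dots,m)$ and $\nu=\nu(\mathbf m)=2\lambda$. Let $N_\infty$ be the kernel of $N[[u^{-1}]]\to N$. Expansion at $\infty$ gives a map
\[
\ev:\mathcal R^\nu\to N_\infty/u^{-\lambda}N_\infty u^\lambda
\]
to an affine space of dimension $\sum_{\beta>0}\langle\lambda,\beta\rangle=|\nu|$.

Over $F$, put $x_q=u^{-\lambda}qu^\lambda$, and let $\Sigma$ be the fibre of $\ev$ through $x_q$. Thus $x\in\Sigma$ exactly when $u^\lambda xu^{-\lambda}$ tends to $q$ at $\infty$. In that case $\Delta_{0,i}(x)$ vanishes to order $\nu_i$ at $\infty$. Counting zeros and poles, we find:
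\begin{equation}\label{eq:nozero}
\Delta_{0,i}(x)\text{ has the same polar divisor as }v_{0,i}x\text{, and has no finite zero.}
\end{equation}
In particular $x$ takes values in $U$ away from its poles and $\infty$.

\begin{lem}\label{lem:finite}
The map $\varpi:\Sigma\to\A^{|\nu|}$ is finite.
\end{lem}

\begin{proof}
The action $(c\cdot x)(u)=c^{-\lambda}x(u/c)c^\lambda$ preserves $\Sigma$ and multiplies the poles by $c$. As $c\to0$, the monic denominator of $v_{0,i}(c\cdot x)$ tends to $u^{\nu_i}$. The numerator tends to $u^{\nu_i}v_{0,i}x_q$, which is nonzero at $u=0$. So every point of $\Sigma$ flows to $x_q$ inside $\mathcal R^\nu$.

Hence $\Sigma$ is closed in an invariant affine neighbourhood of $x_q$, and is an affine cone with vertex $x_q$. By (\ref{eq:nozero}) and Lemma \ref{lem:curve}(iii), the vertex is its only point over $0$. A graded map with this property is finite.
\end{proof}

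Suppose $\sum\nu(P_a)=\nu$. By Lemma \ref{lem:finite} and conservation of number (Section 10.2 \cite{Fu}), the intersection number $I(\mathbf P)$ of $Z_{\mathbf P}(\mathbf s)$ with the fibre $\Sigma$ of $\ev$ does not depend on $\mathbf s\in\A^r$.

\begin{lem}\label{lem:count}
We have $I(\mathbf P)=\eta(P_1,\dots,P_{r-1},P_r-\mathbf m)$.
\end{lem}

\begin{proof}
Take general $s_a\in\C$ and put $Z=Z_{\mathbf P}(\mathbf s)=\prod Z_{P_a}$. After conjugation by $(u-s_r)^\lambda$, the right side counts the maps $x$ from $\A^1\setminus\{s_a\}$ to $U$ with $\ord_{s_a}t(x)=P_a$ and $u^\lambda xu^{-\lambda}\to q$. By Lemma \ref{lem:datum}(i) these lie in $Z\cap\Sigma$. We must show that every $x_0\in(Z\cap\Sigma)(F)$ is such a map, and has intersection multiplicity one.

Choose a formal arc through $\ev(x_q)$ that lies in no proper subvariety. The multiplicity at $x_0$ is the number of its Puiseux lifts to $Z$ through $x_0$. After reparametrizing, let $x\in Z(F[[\tau]])$ be one of them. Its generic point is generic in $Z$, so its Lusztig datum at $s_a$ is $P_a$.

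Put $A=F[u,\prod(u-s_a)^{-1}]$. By (\ref{eq:nozero}), $x\in U(A[[\tau]])$. Let $J=\Omega(\partial_1x,\dots,\partial_\ell x)$, and let $J_i$ be the same expression with $\partial_i$ replaced by $\partial_\tau$. These lie in $A[[\tau]]$.

Put $z=u-s_a$. The pole of $\Delta_{0,i}(x)$ at $s_a$ has order at most $\langle\nu(P_a),\omega_i\rangle$, and $x_0$ attains this bound by (\ref{eq:nozero}). So $\Delta_{0,i}(x)$ is a unit of $F[[\tau,z]][z^{-1}]$, and $J,J_i$ lie in this ring. By (\ref{eq:log}) they also lie in $F((\tau))[[z]]$, hence in $F[[\tau,z]]$.

This holds for every $a$, so $J,J_i\in F[u][[\tau]]$. By Lemma \ref{lem:curve}(i), $J\equiv1\bmod\tau$. Cramer's rule now gives
\begin{equation}\label{eq:flow}
\partial_\tau x=\sum_ic_i\,\partial_ix,\qquad c_i=J_i/J\in F[u][[\tau]].
\end{equation}

Let $g\in\C[N]$ and write $g(x)=\sum g_j\tau^j$. The $\partial_i$ do not lower orders at $s_a$. So (\ref{eq:flow}) and induction on $j$ give $\ord_{s_a}g_j\geq\ord_{s_a}g_0$. Thus $g(x)$ and $g(x_0)$ have the same order at $s_a$, and $x_0$ has Lusztig datum $P_a$ there. By (\ref{eq:nozero}), Lemma \ref{lem:curve}(ii) and Lemma \ref{lem:datum}, we get $\ord_{s_a}t(x_0)=P_a$.

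Suppose $x'$ is a second lift through $x_0$, with the same parameter $\tau$. Write $x^{-1}x'=\exp(\tau^j\xi+\cdots)$ with $\xi\neq0$. Comparing (\ref{eq:flow}) for $x$ and $x'$ at order $\tau^{j-1}$ gives
\[
\xi=\sum_ib_i\,x_0^{-1}\partial_ix_0,\qquad b_i\in F[u].
\]
Since $\ev(x)=\ev(x')$, the vector $\mathrm{Ad}(u^\lambda)\xi$ vanishes at $\infty$. The vectors $\mathrm{Ad}(u^\lambda)(x_0^{-1}\partial_ix_0)$ tend to the basis $q^{-1}\partial_iq$. So the polynomials $b_i$ vanish at $\infty$, and $\xi=0$. This contradiction shows that the lift is unique.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fusion}]
By factorization we may let the points collide one at a time, so it suffices to treat $r=2$. Write $Z_{P_1,P_2}(0)=\sum c_R[Z_R]$, with $c_R=0$ for all other $R\in\Lambda$.

Let $R'\in\Lambda$ satisfy $\nu(R')=\nu(P_1+P_2)$, and choose $m$ with $P_3=\mathbf m-R'\in\N^\ell$. Computing $I$ at $\mathbf s=(0,0,1)$ gives $I(P_1,P_2,P_3)=\sum c_R\,I(R,P_3)$. By Lemma \ref{lem:count}, Theorem \ref{theo:mandel} and associativity,
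\[
\sum_R\big(c_R-\alpha(P_1,P_2;R)\big)\,\alpha(R,-R';0)=0 .
\]
Suppose one of the differences is nonzero. Take for $R'$ an index of a nonzero difference that is minimal for the order defined by $\Lambda^+$. Then the sum reduces to that difference, a contradiction.
\end{proof}

\section{The general linear groups}

We consider three cases. In each, $Y$ is the set of invertible elements in a space $E$ of $n\times n$ matrices, on which $G$ acts by $g\mapsto agb^t$ or $g\mapsto aga^t$. In case (H), $n$ is even.
\[
\begin{array}{c|c|c|c|c|c}
&\text{real form}&G&K&E&H\\\hline
\text{(C)}&GL_n(\C)&GL_n\times GL_n&GL_n&\text{all}&SL_{2n}\\
\text{(R)}&GL_n(\mathbb R)&GL_n&O_n&\text{symmetric}&Sp_{2n}\\
\text{(H)}&GL_{n/2}(\mathbb H)&GL_n&Sp_n&\text{skew}&Spin_{2n}
\end{array}
\]

Take $B$ lower triangular. Write $g_{[i,j]}$ for the top left $i\times j$ block of $g\in E$. Let $p(g)$ be the partial permutation matrix whose blocks have the same ranks as those of $g$. The map $p$ identifies the $B$-orbits on $Y$ with permutations, involutions and fixed point free involutions respectively.

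Let $\Lambda_E$ have basis $e_{ij}$, where $e_{ij}=e_{ji}$ in cases (R) and (H), and $i\neq j$ in case (H). Let $[g]\in\Lambda_E$ be the sum of the distinct $e_{ij}$ with $p(g)_{ij}=1$. For an orbit $S$, put $[S]=[g]$ with $g\in S$.

The theta functions on $\Lambda_E$ are defined by the following initial data. The basic pair is
\[
\phi=e^*_{i+1,j+1}-e^*_{ij},\qquad d=e_{i,j+1}+e_{i+1,j}-e_{ij}-e_{i+1,j+1}.
\]
In case (C) take it for all $i,j<n$. In cases (R) and (H) take it for $i+2\leq j<n$, and add the following pairs for every $i$ where the indices are defined:
\[
\begin{array}{lll}
\text{(R)}&\phi=e^*_{i+1,i+1}-e^*_{ii},&d=e_{i,i+1}-e_{ii}-e_{i+1,i+1};\\
\text{(R)}&\phi=e^*_{i+1,i+2}-e^*_{i,i+1},&d=e_{i,i+2}+2e_{i+1,i+1}-e_{i,i+1}-e_{i+1,i+2};\\
\text{(H)}&\phi=e^*_{i+2,i+3}-e^*_{i,i+1},&d=e_{i,i+2}+e_{i+1,i+3}-e_{i,i+1}-e_{i+2,i+3}.
\end{array}
\]

\begin{theo}\label{theo:main}
In each of the three cases, the following hold for every orbit $S$.
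\begin{enumerate}[i.]
\item Let $Q\supset B$ be a real parabolic subgroup with $r$ diagonal blocks, and let $S_L=S_1\times\dots\times S_r$. View $S_a$ as a set of matrices supported in the $a$-th block. Then the coefficient in (\ref{eq:new}) is
\[
a(S,S_L)=\alpha([S_1],\dots,[S_r];[S]).
\]
\item If $S'$ is an orbit and $[S']=e_{i_1j_1}+\dots+e_{i_rj_r}$, then
\[
b(S,S')=\alpha(e_{i_1j_1},\dots,e_{i_rj_r};[S]).
\]
\end{enumerate}
\end{theo}

For example, in case (R) with $n=3$ one has $\vartheta_{e_{12}}\vartheta_{e_{33}}=\vartheta_{e_{12}+e_{33}}+\vartheta_{e_{13}+e_{22}}$. This describes induction from the closed orbit of $GL_2\times GL_1$. The first summand is the explicit term of (\ref{eq:old}), and the second is the boundary term.

To prove the theorem, embed $E$ in $N\subset H$ as the abelian radical of matrices $\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$. Order the basis of $\C^{2n}$ as $1,\dots,n,n',\dots,1'$, with $x_{ij}$ in position $(i,j')$. The roots $\beta_{ij}$ of $E$ then correspond to the $e_{ij}$.

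Choose a reduced word whose first $\dim E$ roots are the $\beta_{ij}$, in order of increasing height. Then $\Lambda_E\subset\Lambda$. The letter at $\beta_{ij}$ is determined by the diagonal $j-i$, except that in case (H) the two spin letters alternate along $j=i+1$. So the data above are exactly (\ref{eq:seed}) for $k\leq\dim E$.

An element of $\Lambda^+\cap\Lambda_E$ involves no $d_k$ with $k>\dim E$, as one sees from the largest $k$ involved. Hence the numbers $\alpha$ with arguments in $\Lambda_E$ are the same for $\Lambda_E$ and for $\Lambda$.

The points of $\mathcal Z$ are the pairs $(g,\gamma)$ with $g\in Y$ and $\gamma g\in E$, such that $\gamma$ is lower triangular and $g^{-1}\gamma g$ is upper triangular. To such a pair we attach the rational function
\[
x(u)=(u-\gamma)^{-1}g\in E .
\]

\begin{lem}\label{lem:resolvent}
The Lusztig datum of $x$ at $s\in\C$ is the sum of those terms $e_{ij}$ of $[g]$ for which $\gamma_{ii}=s$.
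\end{lem}

\begin{proof}
Let $\Pi_s$ be the spectral projector of $\gamma$ at $s$, and put $g_s=\Pi_sg\in E$. The principal part of $x$ at $s$ is $(u-\gamma)^{-1}g_s$.

By the two triangularity conditions, the column space of $g_{[i,j]}$ is stable under $\gamma_{[i,i]}$. Its generalized $s$-eigenspace $V$ is the column space of $(g_s)_{[i,j]}$. Hence $p(g)=\sum_sp(g_s)$. Taking $j=n$ shows that $p(g_s)$ occupies the rows with $\gamma_{ii}=s$. It remains to show that the Lusztig datum is $[g_s]$.

The $[i,j]$ block of the principal part has the form $A_1(u-\gamma|_V)^{-1}A_2$, with $A_1$ injective and $A_2$ surjective. So the largest pole order of its minors is $\dim V$, which is the rank of $(g_s)_{[i,j]}$.

For $k\leq\dim E$, the chamber $w_k$ corresponds to a shuffle of $1,\dots,n$ with $n',\dots,1'$. An initial segment of a shuffle is a set of rows $\{1,\dots,i,n',\dots,(j+1)'\}$. The nonzero maximal minors of $\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ on these rows are, up to sign, the minors of $x_{[i,j]}$. For $k\geq\dim E$ we have $E\subset w_kN^-w_k^{-1}$. Therefore the Lusztig datum depends only on $p(g_s)$.

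We may thus replace $x$ by $\sum X_\beta/(u-s)$, where the $X_\beta$ are root vectors for the terms of $[g_s]$. These roots are strongly orthogonal, so the computation takes place in commuting copies of $SL_2$. The factor for $\beta_j$ contributes the coweight $-\beta_j^\vee$ in the chambers $w_k$ with $k<j$, and $0$ in the others. The datum is therefore $[g_s]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
The coweight $\nu=\nu([S])$ does not depend on $S$. The number $|\nu|$ is $n^2$, $n(n+1)/2$ or $n(n-1)/2$, so it equals $\dim Y$.

By Lemma \ref{lem:resolvent}, $(g,\gamma)\mapsto x$ maps $\mathcal Z_{red}$ to $\mathcal R^\nu$. This is a locally closed embedding, since $x=g/u+\gamma g/u^2+\cdots$ recovers $(g,\gamma)$. By the lemma and equality of dimensions, it maps $T^*_S$ onto a dense subset of $Z_{[S]}$.

By Section 2, the integers in (i) and (ii) are both multiplicities of $T^*_S$ in the limit of a family (\ref{eq:shift}). Along that family, $\gamma$ has diagonal $s\sigma$.

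In (i) the orbit is $S'=U_Q\cdot S_L$, and $\sigma$ takes distinct values $\sigma_1,\dots,\sigma_r$ on the blocks. Put $P_a=[S_a]$.

In (ii) the orbit $S'$ contains a torus of monomial matrices. Its coordinates extend to eigenfunctions on $S'$, one for each term of $[S']$. Each of these is a quotient of eigenfunctions regular on $\overline{S'}$. Multiplying $f$ by a general product of the latter, we arrange that $\sigma$ takes distinct values $\sigma_1,\dots,\sigma_r$ on the terms of $[S']$. Put $P_a=e_{i_aj_a}$.

In both situations, the lemma and equality of dimensions show that for $s\neq0$ the member $T^*_{S'}+s\,d\log f$ is dense in $Z_{\mathbf P}(s\sigma_1,\dots,s\sigma_r)$. Its limit in $\mathcal R^\nu$ is therefore $Z_{\mathbf P}(0)$. The image of $\mathcal Z_{red}$ is locally closed and contains the generic point of $Z_{[S]}$. So the multiplicity we want is that of $Z_{[S]}$ in $Z_{\mathbf P}(0)$, and Proposition \ref{prop:fusion} computes it.
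\end{proof}

\section{Micro-packets}

We follow Chapters 6 and 19 \cite{ABV}. A Langlands parameter $\varphi$ defines an orbit $S_\varphi$ in a component
\[
X_y={}^\vee G\times_{K_y}{}^\vee G(\lambda)/P(\lambda)
\]
of the space of geometric parameters. Irreducible representations $\pi(\xi)$ of strong real forms correspond to irreducible perverse sheaves $\mathcal P(\xi)$. The multiplicity of $\pi(\xi)$ in the micro-packet $\Pi^{mic}_\varphi$ is $\mic_{S_\varphi}(\mathcal P(\xi))$.

\subsection{Unitary groups}

For the inner class of the groups $U(p,q)$, we have ${}^\vee G=GL_n$. The element $y$ acts as the inverse adjoint for a nondegenerate bilinear form, and ${}^\vee G(\lambda)$ is the centralizer of the asymmetry of that form.

The form is symmetric on the eigenspace $1$ of the asymmetry and skew on the eigenspace $-1$. It pairs the remaining eigenspaces $c$ and $c^{-1}$. So $({}^\vee G(\lambda),K_y)$ is a product of pairs of types (R), (H) and (C). For such a product, $b(S,S')$ is the product of the broken line counts of Theorem \ref{theo:main}(ii) over the factors.

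Let $\widetilde S_\varphi$ be the open $K_y$-orbit over $S_\varphi$ in the full flag variety of ${}^\vee G(\lambda)$. Let $\chi_{S'}(\xi)$ be the Euler characteristic of the stalk, along an orbit $S'$, of the perverse pullback of $\mathcal P(\xi)$ to that variety. These integers are computed by the Kazhdan--Lusztig--Vogan algorithm (Chapter 16 \cite{ABV}).

\begin{theo}\label{theo:unitary}
Let $\varphi$ be any Langlands parameter for the real unitary groups, and let $\xi$ lie in the same component $X_y$. The multiplicity of $\pi(\xi)$ in $\Pi^{mic}_\varphi$ is
\[
\sum_{S'}(-1)^{\dim S'}\,\chi_{S'}(\xi)\,b(\widetilde S_\varphi,S').
\]
\end{theo}

\begin{proof}
Microlocal multiplicities are preserved by the passage to an induced bundle (Proposition 20.2 \cite{ABV}) and by smooth pullback. The pullback of $\mathcal P(\xi)$ has the same stalk Euler characteristics as
\[
\sum_{S'}(-1)^{\dim S'}\chi_{S'}(\xi)\,j_{S'!}\C[\dim S'].
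\]
So it has the same characteristic cycle, and Theorem \ref{theo:main}(ii) applies.
\end{proof}

\subsection{The Adams--Johnson packets}

\begin{theo}\label{theo:AJ}
Consider the inner class of a compact semisimple group. Let $\varphi$ have the infinitesimal character of the trivial representation, and lie in the component $X_y$ of the discrete series parameter.
\begin{enumerate}[i.]
\item The largest multiplicity in $\Pi^{mic}_\varphi$ is $\len(S_\varphi)$. It is attained by the trivial representation of the compact form.
\item Suppose the group is simply laced. Then $\Pi^{mic}_\varphi$ is multiplicity free on all strong real forms if and only if $\varphi$ comes from an Adams--Johnson parameter.
\end{enumerate}
\end{theo}

\begin{proof}
We apply Section 2 with $G$ the dual group. Its involution is split. Take a maximal torus $T\subset B$ on which $\theta$ is inversion.

(i) The compact form has only one standard module with this infinitesimal character. By Corollary 15.13 \cite{ABV}, the sheaf of its trivial representation has the class of a rank one local system on the open orbit, extended by zero. Its multiplicity is $\len(S_\varphi)$ by Corollary \ref{cor:split}. Every irreducible sheaf is a quotient of a perverse sheaf $j_{S'!}\mathcal L[\dim S']$ with $\mathcal L$ of rank one, so (\ref{eq:bound}) gives the upper bound.

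(ii) Since $\dim B=\dim Y$, the following are equivalent: $\len(S)=1$; the moment map is a submersion at a point of $T^*_S$; such a point has finite stabilizer; $T^*_S$ has a dense $B$-orbit. Arthur parameters have the last property (Proposition 22.9 \cite{ABV}). This proves one implication.

Conversely suppose $\len(S_\varphi)=1$. Choose a holomorphic section $s\mapsto(y(s),\gamma(s))$ of $\pi$ on a small ball around $0\in\mathfrak t$, through a general point of $T^*_{S_\varphi}$, with finite stabilizers.

We first localize. Let $s_0$ lie in the ball, with centralizer $M$. Near $s_0$ we can conjugate the section holomorphically by $B$ so that $\gamma(s)\in\mathfrak m\cap\mathfrak b$. The semisimple part of $\gamma(s)$ lies in a Cartan subspace of $\mathfrak p_{y(s)}$, which is a Cartan subalgebra of $\mathfrak m$. A point $y$ with $\mathfrak t\subset\mathfrak p_y$ lies in $T\cdot o$. Hence $y(s)\in M\cdot o$, and we obtain a section of the same kind for $M$.

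At a general point of a root hyperplane $\alpha^\perp$, the group $M$ has semisimple rank one, and there are two possibilities. Either $y(s)$ is in the open orbit and $\gamma(s)$ is semisimple, or $y(s)$ is in a closed orbit for $M$ and $\gamma(s)$ is regular. Let $R$ be the set of positive roots of the second kind.

Let $f_i$ be the function (\ref{eq:f}) for the $i$-th maximal parabolic subgroup. Off the root hyperplanes $y(s)$ lies in the open orbit. By the rank one case,
\begin{equation}\label{eq:zeros}
\{s:f_i(y(s))=0\}\ \text{ is the union of the }\alpha^\perp\text{ with }\alpha\in R,\ \langle\omega_i,\alpha^\vee\rangle\neq0 .
\end{equation}

Now let $M$ have type $A_2$, with simple roots $\alpha,\beta$. It has four orbits. On the open orbit, $R$ contains no root of $M$. Each orbit of codimension one lies on exactly one of the two boundary divisors. There (\ref{eq:zeros}) for $M$ shows that $R$ contains exactly one root of $M$, a simple one, and $\gamma(s_0)$ has a nonzero component along it. On the closed orbit $\gamma(s_0)$ is regular, so $R$ contains all three roots.

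Thus $\alpha+\beta\in R$ if and only if $\alpha,\beta\in R$. By induction on height, $R$ is the set of positive roots of the Levi factor $L$ of a parabolic subgroup $Q\supset B$. By (\ref{eq:zeros}), $y(0)\in Q\cdot o$. So we may assume $y(0)\in L\cdot o$ and $\gamma(0)\in\mathfrak l$.

Let $\alpha$ be a simple root of $L$, and suppose the component $\gamma_\alpha(0)$ vanishes. Then the locus $\alpha(s)=\gamma_\alpha(s)=0$ has codimension at most two. It contains a point whose centralizer has type $A_1$, $A_1\times A_1$ or $A_2$. Since $\alpha\in R$, the cases just examined give $\gamma_\alpha\ne0$ there, a contradiction. So $\gamma(0)$ is a principal nilpotent element of $\mathfrak l$.

Complete $\gamma(0)$ to an $\mathfrak{sl}_2$-triple in $\mathfrak l$ whose neutral element $h$ is fixed by $\theta_{y(0)}$. Represent $\varphi$ by a pair $(y,\lambda)$ as in Proposition 5.6 \cite{ABV}, with $y$ inducing $\theta_{y(0)}$ and $\lambda\in\mathfrak b$ commuting with $h$. As the infinitesimal character is trivial, $\lambda_0=\lambda-h/2$ has centralizer $L$. The element $y_0=y\exp(-\pi ih/2)$ centralizes the triple and acts by $-1$ on the centre of $\mathfrak l$. So $(y_0,\lambda_0)$ and the triple define an Arthur parameter $\psi$ with $\varphi_\psi=\varphi$, which satisfies conditions (AJ1)--(AJ3) of Section 4.3 \cite{Ar}.
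\end{proof}

\end{document}
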